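\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\bF}{\mathbf F}
\newcommand{\dv}{\operatorname{div}}

\title{Reconnection and passage of Abelian Higgs vortex lines\\ at every angle and speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study collisions of vortex lines in the Abelian Higgs model on $\R^{1+3}$ at the critical coupling, as the width of the lines tends to zero. The Nambu--Goto description of this limit has been justified up to the first collision. Reconnection has been obtained in the adiabatic regime, where the angle and the speed of the lines tend to zero.

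We continue the limit through a collision. For any two Nambu--Goto strings that cross transversally, at any angle and any speed below that of light, we construct exact solutions that converge to the reconnected strings, with no loss of energy. We also construct exact solutions that have the same limit before the collision and converge to strings that pass through each other. Thus the reconnection rule of cosmic string theory is always compatible with the field equations, but it is never forced by the limit of the incoming data.

The proof deforms the two worldsheets so that they touch at branch points, resolves each branch point by a wave map into the two-vortex moduli space, and follows the solution out to the macroscopic scale by a Lorentz covariant form of the Bogomolny inequality.
\end{abstract}

\chapter{Abelian Higgs vortex lines}

\section{Introduction}

The Abelian Higgs model couples a complex function $\Phi$ to a real one-form $A$ on $\R^{1+3}$. Put $D_\mu=\pa_\mu-iA_\mu$, $F=dA$ and $(a,b)=\Re(a\bar b)$, and use the Minkowski metric $g$ of signature $(-,+,+,+)$. At the critical coupling the equations are
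\begin{equation}\label{AH}
D^\mu D_\mu\Phi+\frac{1-|\Phi|^2}{2\ep^2}\,\Phi=0,\qquad
\ep^2\pa^\mu F_{\mu\nu}+(i\Phi,D_\nu\Phi)=0 .
\end{equation}
They are invariant under the gauge transformations $(\Phi,A)\mapsto(e^{i\chi}\Phi,A+d\chi)$. The parameter $\ep$ is the width of a vortex.

Jaffe and Taubes \cite{JT} classified the static planar solutions by the zeros of $\Phi$. Stuart \cite{St} and Palvelev \cite{Pa} proved that slow planar vortices follow geodesics of the resulting moduli space. In three space dimensions a vortex is a line, and two regimes have been analyzed.
\begin{itemize}
\item Czubak and Jerrard \cite{CJ} proved that thin lines follow timelike minimal surfaces, that is, Nambu--Goto strings. The surface has to be embedded, so the result stops before the first collision.
\item Geevechi \cite{Ge} constructed solutions in which several lines are governed by a wave map into the moduli space. Geevechi and Jerrard \cite{GJ} extended this and deduced that such lines can reconnect. Here the angle and the speed tend to zero. The lines also stay within a bounded number of widths of each other, so the event cannot be seen in the thin limit.
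\end{itemize}
For the Gross--Pitaevskii equation, reconnecting zero sets were constructed by a different method in \cite{EP}.

The theory of cosmic strings completes the Nambu--Goto law by a rule: two strings that cross exchange partners \cite{VS}. The rule rests on simulations \cite{Ma} and on moduli space arguments for small angles and speeds \cite{HH}. At very high speeds, simulations show a second exchange that undoes the first \cite{AdP}.

We address two questions. Is the rule compatible with \eqref{AH} at a given angle and speed? Does it follow from \eqref{AH} once the incoming fields converge to two strings? Theorem \ref{main} answers yes to the first and no to the second, for every transversal collision.

Our solutions are specially prepared. The incoming strings carry wiggles whose size and energy tend to zero, and these select the outcome. We make no claim about the unperturbed superposition of two straight strings, about which outcome is typical, or about other couplings.

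\subsection*{Organization of the paper}
Section \ref{static} collects what we need on pairs of planar vortices. Chapter \ref{dyn} states and proves the main result. The appendix contains two auxiliary lemmas.

\section{Static two-vortex configurations}\label{static}

\subsection{Zero modes and the moduli space}

In this section $\ep=1$. Write $y=x_1+ix_2$, $\pa_\pm=\pa_1\pm i\pa_2$ and $D_\pm=D_1\pm iD_2$, and identify a planar one-form with $A_1+iA_2$. For $c\in\C$ let $P=y^2-c$. The vortex $\psi(c)=(\phi,A)$ with the zeros of $P$ is
\[
\phi=Pe^{-H/2},\qquad A=\tfrac i2\pa_+H,\qquad \Delta H=1-\rho,\qquad \rho=|\phi|^2<1 .
\]
It is unique and smooth in $(y,c)$. As $|y|\to\infty$, $\log\rho$ decays exponentially with all derivatives in $y$ and $c$, locally uniformly in $c$ (\cite{JT}, \cite[Chapter 1]{Ge}).

Let $\mathcal E(\psi)=0$ denote the static second order equations, and let $\cG\chi=(i\phi\chi,d\chi)$, so that $\cG^*\cG=-\Delta+\rho$. The gauge fixed linearization is \cite{St}
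\[
L=d\mathcal E+\cG\cG^*=\cD^*\cD,\qquad
\cD(\tilde\phi,\tilde a)=(D_+\tilde\phi-i\phi\tilde a,\ \pa_-\tilde a+i\bar\phi\tilde\phi).
\]
The elements of $\ker L$ are the zero modes, and $\Pi$ is the orthogonal projection onto them. A tangent vector $\dot c$ gives the zero mode $n(\dot c)$, obtained from $d\psi(\dot c)$ by removing its component in the range of $\cG$. These are all the zero modes that are invariant under $y\mapsto-y$. Their $L^2$ norm defines a conformal metric on the $c$-plane, invariant under rotations and reflections. We call this surface $M_2^0$.

We often use the following consequence of Poincar\'e's inequality. If $V\ge0$, and $V\ge\frac12$ on half of each cube of a fixed grid, then $-\Delta+V$ has a positive lower bound that depends only on the grid.

The next lemma is a rough version of the asymptotics in \cite{Sa,MS}. Write $c=\sigma^2$, and let $(\phi_\pm,A_\pm)$ be the unit vortex centered at $\pm\sigma$.

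\begin{lemma}\label{two}
\textup{(i)} There is $\kappa>0$ such that, as $|\sigma|\to\infty$,
\[
\psi(\sigma^2)=(\phi_+\phi_-,A_++A_-)+O(e^{-\kappa|\sigma|}),\qquad
n=\sum_\pm\mp\dot\sigma^j\big(\phi_\mp D_j\phi_\pm,\ \iota_{\pa_j}dA_\pm\big)+O(e^{-\kappa|\sigma|}|\dot\sigma|),
\]
in every $H^k(\R^2)$ and with all derivatives in $\sigma$. After multiplication by a constant, which we fix from now on, the metric is $|d\sigma|^2+O(e^{-\kappa|\sigma|})$, with all derivatives.

\textup{(ii)} The operator $-\Delta+\rho$, and $L$ on $(\ker L)^\perp$, have positive lower bounds independent of $c$. The functions $D\phi$, $1-\rho$ and the zero modes of unit norm decay exponentially in the distance from $\pm\sigma$, with their covariant derivatives, uniformly in $c$.
\end{lemma}

\begin{proof}
The function $h=H-H_+-H_-$ solves
\[
-\Delta h+\rho_+\rho_-(1-e^{-h})=(1-\rho_+)(1-\rho_-).
\]
The right side is exponentially small in every $H^k$, and $-\Delta+\rho_+\rho_-$ is uniformly coercive. The implicit function theorem and uniqueness give the first formula. The sum in the second formula is the derivative of the product configuration plus a gauge direction. Its image under $\cG^*$ is exponentially small, and is removed by inverting $-\Delta+\rho$. Each summand has norm $\mathrm{const}\cdot|\dot\sigma|$ and the two are orthogonal, up to exponentially small errors. This proves (i).

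In particular $\rho$ is close to $1$ outside two discs of fixed radius. A direct computation gives
\[
\cD\cD^*=\big(-D_jD_j+\tfrac12(1+\rho)\big)\oplus(-\Delta+\rho).
\]
This operator is uniformly coercive and has the same nonzero spectrum as $L$. The decay follows from the maximum principle outside the two discs and interior estimates.
\end{proof}

Use the chart $c$ on a compact set and the chart $\sigma$ outside it. Then $\psi$ and the gauge function that relates $d\psi$ to $n$ have uniformly bounded derivatives. So does $\Pi=1-\cD^*(\cD\cD^*)^{-1}\cD$, in operator norm.

\subsection{A bound on the metric}

Write the metric as $ds^2+G(s)^2d\vartheta^2$, where $\vartheta=\arg c$ and $s$ is the distance from $c=0$.

\begin{lemma}\label{Gp}
For $s>0$ we have $0<G'(s)\le\frac32$.
\end{lemma}

\begin{proof}
The vectors $\big((-\dot c+P\chi)e^{-H/2},-i\pa_+\chi\big)$, with $\chi\in H^1(\R^2;\C)$, are annihilated by the first component of $\cD$. The one of least norm is annihilated by the second component too, so it is $n(\dot c)$. Take $\dot c=c=m^2$ and rescale $y$ by $m$. With $\rho_m(y)=\rho(my;m^2)$,
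\[
G^2=\mathrm{const}\cdot\min_\chi\int m^2\rho_m\Big|\chi-\frac1{y^2-1}\Big|^2+|\pa_+\chi|^2 .
\]
Since $ds=2G\,d\log m$, we have $G'=\frac14\,d\log G^2/d\log m$. Differentiating at the minimizer, we see that it suffices to prove $0\le f\le4$ for $f=m\pa_m\log\rho_m$.

The lower bound follows from $(-\Delta+m^2\rho_m)f=2m^2(1-\rho_m)$. For the upper bound we adapt an argument of Schumacher \cite{Sc}. If $\pa$ is a constant holomorphic vector field in $(y,c)$, then
\[
(-\Delta+\rho)\,\pa\bar\pa H=|\pa P-P\pa H|^2e^{-H}\ge0 ,
\]
and $\pa\bar\pa H\to0$ as $|y|\to\infty$. So $H$ is plurisubharmonic on $\C^2$. The function $m\mapsto H(my,m^2)$ is therefore subharmonic and radial on $\C$, hence nondecreasing in $|m|$. Finally, $\log\rho_m=4\log m+\log|y^2-1|^2-H(my,m^2)$.
\end{proof}

\chapter{Collision of vortex lines at the critical coupling}\label{dyn}

\section{Notation}
\begin{enumerate}
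\item Points are $(t,x)=(t,y,z)$ with $y\in\C$. We write $m\cdot n$ for the Minkowski product, $|m|$ for the Euclidean norm and $\langle\,,\rangle$ for $L^2$ products. \emph{Core units} are the coordinates $(t,x)/\ep$, in which \eqref{AH} holds with $\ep=1$. The symbol $O(\theta^{a-})$ means $O(\theta^{b})$ for every $b<a$.

\item Put $w=(1-|\Phi|^2)/(2\ep)$ and $\bF=(D\Phi,\ep F,w)$. The stress-energy tensor and the vorticity are
\begin{align*}
T_{\mu\nu}&=2(D_\mu\Phi,D_\nu\Phi)+2\ep^2F_{\mu\lambda}F_\nu{}^\lambda
-g_{\mu\nu}\Big((D^\lambda\Phi,D_\lambda\Phi)+\tfrac{\ep^2}2F^{\kappa\lambda}F_{\kappa\lambda}+w^2\Big),\\
\omega_{\mu\nu}&=2(iD_\mu\Phi,D_\nu\Phi)+2\ep wF_{\mu\nu}.
\end{align*}
The energy density is $e=T_{00}=|\bF|^2$. We set
\[
\Theta=T+*\omega,\qquad\text{where }(*\omega)_{03}=\omega_{12}.
\]
The symmetric and antisymmetric parts of $\Theta$ recover $T$ and $\omega$. Since $\omega=d\big(A+(i\Phi,D\Phi)\big)$, the tensor $\Theta$ of a solution is divergence free in each index.

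\item A \emph{string} is a surface $X(u,v)=a(u)+b(v)$, where $a'(u)$ and $b'(v)$ are future null vectors that are never parallel. This is the general Nambu--Goto solution. The order of $u,v$ orients it. For a union $\Gamma$ of pieces of strings we set
\[
\Theta[\Gamma]^{\mu\nu}=4\pi\sum\iint X_v^\mu X_u^\nu\,\delta_{X(u,v)}\,du\,dv .
\]
Its symmetric part is the Nambu--Goto stress-energy tensor with tension $2\pi$. The static unit vortex along the $z$-axis corresponds to $u=t-z$, $v=t+z$. We call its images under proper orthochronous Poincar\'e transformations \emph{straight vortices}.

\item Cauchy data are quadruples $(\Phi,A_j,D_t\Phi,F_{0j})$. Gauss's law is $(i\Phi,D_t\Phi)=\pa_jF_{0j}$. Smooth data that satisfy it and equal the vacuum outside a compact set have a global smooth solution. It is unique up to gauge in each domain of dependence (\cite{EM}; see also \cite[Section 1.6]{CJ}).
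\end{enumerate}

\section{Main result}

Let $X_i=a_i(u)+b_i(v)$, $i=1,2$, be smooth strings with $a_i(0)=b_i(0)=0$. They \emph{cross transversally} if the four vectors $a_i'(0),b_i'(0)$ are linearly independent. For two straight strings in their center of mass frame, this allows every angle in $(0,\pi)$ and every speed in $(0,1)$.

Let $\Gamma_{\rm pass}$ be the union of the two strings. Let $\Gamma_{\rm rec}$ be obtained from it by the reconnection rule: for $u,v>0$, replace $a_1+b_1$ and $a_2+b_2$ by $a_1+b_2$ and $a_2+b_1$.

\begin{theorem}\label{main}
Let two smooth strings cross transversally at the origin. There is a neighborhood $\U$ of the origin with the following property. For each $\Gamma\in\{\Gamma_{\rm rec},\Gamma_{\rm pass}\}$ there are smooth finite energy solutions $(\Phi_\ep,A_\ep)$ of \eqref{AH} on $\R^{1+3}$ such that
\[
\Theta(\Phi_\ep,A_\ep)\rightharpoonup\Theta[\Gamma]\qquad\text{as measures in $\U$, as }\ep\to0 .
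\]
If the two strings are straight, one can take $\U=\R^{1+3}$.
\end{theorem}

The two surfaces coincide outside the forward light cone of the origin. In the frame chosen in Section \ref{sheets} this gives the following.

\begin{corollary}\label{cor}
On every slice $\{t=t_0\}\cap\U$ with $t_0<0$, the energy, momentum and vorticity densities of both families converge to those of the same two disjoint smooth strings. The limits of the two families differ for $t>0$.
\end{corollary}

We deduce Theorem \ref{main} from a result on branched surfaces. Let $\sigma(u,v)\in\C$ be defined up to sign, with $\sigma^2$ continuous and with finitely many zeros. Suppose that away from the zeros each branch is locally $\alpha(u)+\beta(v)$, with $|\alpha'|,|\beta'|\le\mu'<1$. Then $|\sigma_u|$ depends only on $u$, and $|\sigma_v|$ only on $v$. The formulas
\begin{equation}\label{graph}
t-z=u+\int_0^v|\sigma_v|^2,\qquad t+z=v+\int_0^u|\sigma_u|^2,\qquad y=\pm\sigma
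\end{equation}
define a string with two sheets, because $X_u,X_v$ are null and $X_u\cdot X_v=-\frac12|1-\sigma_u\bar\sigma_v|^2$. The map $(u,v)\mapsto(t-z,t+z)$ is the identity plus a contraction, so it is bi-Lipschitz. Hence the surface is embedded away from the zeros of $\sigma$.

The model is the function $\sigma_*$ that equals
\[
u^2+e^{i\pi/4}v^2,\qquad iu^2+e^{i\pi/4}v^2,\qquad iu^2+e^{3i\pi/4}v^2,\qquad -u^2+e^{3i\pi/4}v^2
\]
in the first, second, third and fourth quadrant. It changes sign around the origin, and
\begin{equation}\label{model}
|\sigma_*|\ge\cos(\pi/8)\,(u^2+v^2).
\end{equation}

\begin{definition}
A \emph{branch point} of $\Gamma$ is a point near which $\Gamma$ agrees with the surface of $\sigma_*$ near the origin, up to a translation and an orthogonal map of the $y$-plane. Let $\U=\{|t|+|x|<R_0\}$. A relatively closed subset $\Gamma$ of a neighborhood of $\overline\U$ is \emph{admissible} if:
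\begin{itemize}
\item it has a finite nonempty set of branch points, all in $\U\cap\{t=0\}$;
\item away from them it is an embedded, consistently oriented $C^{1,1}$ string, smooth near $\{t=0\}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{branched}
For every admissible $\Gamma$ there are smooth finite energy solutions of \eqref{AH} with $\Theta(\Phi_\ep,A_\ep)\rightharpoonup\Theta[\Gamma]$ in $\U$. On the time slices of $\U$, their energy is at most the energy of $\Gamma$ near $\overline\U\cap\{t=0\}$, plus $o(1)$.
\end{theorem}

\section{Sketch of the proof}

\subsection{Ansatz: an overview}
The two null curves of a string can be modified independently. We add short wiggles that meet at the collision and make the two sheets tangent there. Reconnection then becomes one branch point, and passage becomes two. Near a branch point the lines are slow and almost parallel. At the scale $\sqrt\ep$ we describe them by a wave map into $M_2^0$ asymptotic to $\sigma_*^2$, and expand to high order as in \cite{Ge,GJ}. We need an unbounded wave map and a logarithmically long slow time, which those papers do not cover, so we give the argument.

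\subsection{Perturbation: an overview}
We prescribe data at $t=0$ and solve in both directions. The expansion controls the solution up to a distance $r_1\sim(\ep\log\frac1\ep)^{1/2}$, where the two lines no longer interact. Beyond it we use a relative energy $\zeta(t)$. At time $t$ the sheets are $t^2$ apart along a length $t$, and we can tell them apart as long as $\zeta\ll t^3$. Interpolating between the sheets makes $\zeta$ grow like a power of $t$. The main point is that this power is at most $5/2$, which is less than $3$.

\section{Approximate solutions}

\subsection{The worldsheets}\label{sheets}

\begin{proposition}\label{approx}
In the setting of Theorem \ref{main} there are a Lorentz frame and $R_0>0$ such that each $\Gamma\in\{\Gamma_{\rm rec},\Gamma_{\rm pass}\}$ is approximated by admissible surfaces $\Gamma_\ell$ of uniformly bounded energy, with $\Theta[\Gamma_\ell]\rightharpoonup\Theta[\Gamma]$ in $\U$ as $\ell\to0$. For straight strings $R_0$ is arbitrary.
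\end{proposition}

\begin{proof}
\emph{Step 1: the frame.} The Lorentz group acts on the sphere of null directions by M\"obius maps. In \eqref{graph}, the directions of $X_u$ and $X_v$ have stereographic coordinates $\pm\sigma_u$ and $\pm1/\bar\sigma_v$. Some M\"obius involution exchanges the directions of $a_1'(0),a_2'(0)$ and also those of $b_1'(0),b_2'(0)$. Conjugate it to $p\mapsto-p$, so that the directions become $\pm p_1$ and $\pm p_2$. Transversality says that they are not on a circle. So $|p_1|\ne|p_2|$ and $p_1/p_2\notin\R$. After an inversion and a dilation, $|p_1|=1/|p_2|=\mu<1$.

After rescaling the parameters, the two tangent planes are thus given by \eqref{graph} with
\[
\sigma=e_1u+e_2v,\qquad |e_1|=|e_2|=\mu,
\]
where $e_1,e_2$ are independent over $\R$. Fix $\mu'\in(\mu,1)$.

\emph{Step 2: piecewise linear models.} For reconnection, take $\sigma=e_1u-e_2v$ for $u,v>0$ and $\sigma=e_1u+e_2v$ elsewhere.

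For passage, define curves $\beta_\pm,\gamma_\pm$ that vanish at $-1$ and have these derivatives:
\[
\begin{array}{c|cccc}
&(-\infty,-1)&(-1,0)&(0,1)&(1,\infty)\\\hline
\beta_\pm'&e_2&\mp e_2&\pm e_1&e_2\\
\gamma_\pm'&e_1&\pm e_1&\mp e_2&e_1
\end{array}
\]
Put $\sigma=\beta_\pm(v)-\gamma_\pm(-u)$ for $\pm(u+v)\le0$. The two formulas agree up to sign when $v$ and $-u$ lie in the same component of $\R\setminus\{\pm1\}$. So $\sigma$ is of the required type, and $\sigma=e_1u+e_2v+O(1)$.

In the basis $e_1,e_2$, the curves $\beta_\pm$ have the vertices $(0,0),(0,\mp1),(\pm1,\mp1)$ and vertical ends. The curves $\gamma_\pm$ have the vertices $(0,0),(\pm1,0),(\pm1,\mp1)$ and horizontal ends. From this one reads off that the only zeros of $\sigma$ are $(u,v)=(1,-1)$ and $(-1,1)$. Both have $t=0$.

Follow a branch of $\sigma$ once around a zero, and record its derivatives along the half-lines in the directions $+u,+v,-u,-v,+u$. For reconnection and for the two zeros of passage we find, respectively,
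\[
(e_1,-e_2,e_1,e_2,-e_1),\qquad (e_1,e_2,e_1,e_2,-e_1),\qquad (e_2,e_2,-e_1,-e_1,-e_2).
\]
Each list can be written as $\mu e^{i\vartheta_j}$ with $|\vartheta_{j+1}-\vartheta_j|<\pi$ and $\vartheta_5-\vartheta_1=\pm\pi$. Now replace $\sigma$ by $\ell\sigma(u/\ell,v/\ell)$.

\emph{Step 3: making the zeros standard.} Put a zero at the origin and take $s_0\ll s_1\ll\ell$. Choose a smooth $f$ with $f(s)=s^2$ near $0$, $f(s)=\mu s$ for $s\ge s_0$, and $0<f'\le\mu'$ for $s>0$. Choose a smooth $\lambda(s)\in[0,1]$, equal to $0$ for $s\le s_0$ and to $1$ for $s\ge s_1$, with $|s\lambda'|$ small. Set
\[
\vartheta_j(s)=\lambda(s)\vartheta_j+(1-\lambda(s))\big(\vartheta_1\pm(j-1)\tfrac\pi4\big).
\]
Replace the ray $s\mu e^{i\vartheta_j}$ by $f(s)e^{i\vartheta_j(s)}$. That is, add the difference to $\sigma$ on the whole corresponding strip $0<\pm u<s_1$ or $0<\pm v<s_1$. The slopes stay below $\mu'$.

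Near the origin the new function is $f(|u|)e^{i\vartheta_j(|u|)}+f(|v|)e^{i\vartheta_k(|v|)}$ with $|j-k|=1$. It can vanish only if $|u|=|v|$ and the two angles differ by $\pi$, and this does not happen. Elsewhere no zero appears, since the change is $O(s_1)$. So the origin is now a branch point.

For passage, also smooth the corners at $u=0$ and $v=0$ by small local changes, so that $\sigma_u=0$ near $u=0$ and $\sigma_v=0$ near $v=0$. The times of the two branch points now differ by a small amount. Inserting at $u=0$ a strip of width $b$ on which $\sigma_u=0$ changes the difference by $b/2$. A strip at $v=0$ changes it by $-b/2$. So we can make the times equal, and translate them to $0$.

The result differs by $O(\ell)$ from the desired pair of straight strings. In particular $|\sigma|\ge c(|u|+|v|)$ outside a square $Q=\{|u|,|v|\le C\ell\}$, with $c,C$ independent of $\ell$. This settles the straight case.

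\emph{Step 4: curved strings.} On each half-plane $\pm u\ge C\ell$, one sheet has $X_u=a_1'(0)$ and the other has $X_u=a_2'(0)$. Let $\varrho$ be smooth and monotone, with $\varrho(u)=0$ for $|u|\le C\ell$ and $\varrho(u)=u$ for $|u|\ge2C\ell$. Add $\int_0^u\big(a_i'(\varrho)-a_i'(0)\big)$ to the corresponding sheet, and do the same in $v$. We again get a string.

The added function vanishes over $Q$, and its Lipschitz constant is $O(R_0)$ on the parameters that matter for $\U$. Take two points of the surface of Step 3, not both over $Q$. Their distance in $\R^{1+3}$ is at least a fixed multiple of their distance in the branched parameter domain. This follows from the bi-Lipschitz projection to $(t,z)$ and, for nearby points on opposite sheets, from the lower bound on $|\sigma|$. So the surface stays embedded if $R_0$ is small, independently of $\ell$.

As $\ell\to0$, the parametrizations converge uniformly, and their derivatives converge boundedly almost everywhere. This gives the convergence of $\Theta[\Gamma_\ell]$ and the energy bound.
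\end{proof}

\subsection{A wave map that resolves the branch point}

\begin{proposition}\label{wm}
There is a smooth map $q_0=\sigma_0^2:\R^2\to M_2^0$ with $\nabla_u\pa_vq_0=0$ such that, for large $|u|+|v|$ and a suitable choice of sign,
\[
|\sigma_0-\sigma_*|+|\pa\sigma_0-\pa\sigma_*|\le C .
\]
On $|u|=|v|>0$ the quotient $\sigma_0/\sigma_*$ is real.
\end{proposition}

\begin{proof}
Prescribe a smooth curve on each axis, with a common value at the origin. This characteristic problem has a unique global smooth solution, as in \cite{Gu}: $|q_u|$ is independent of $v$, $|q_v|$ is independent of $u$, and $M_2^0$ is complete.

First solve it for $U,V\ge0$, with the unit speed meridians $\vartheta=0$ and $\vartheta=\pi/2$ as data. Where $s>0$, use the polar frame $e_s,e_\vartheta$ to write
\[
q_U=\cos a\,e_s-\sin a\,e_\vartheta,\qquad q_V=\cos b\,e_s+\sin b\,e_\vartheta .
\]
The equation becomes
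\begin{equation}\label{ab}
a_V=G'\vartheta_V=\frac{G'}G\sin b,\qquad b_U=-G'\vartheta_U=\frac{G'}G\sin a .
\end{equation}
We have $(a,b)=(0,\pi/2)$ on $V=0$ and $(a,b)=(\pi/2,0)$ on $U=0$.

We claim that $s>0$ and $0<a,b<\pi$ in the open quadrant. Near the corner, $a=\vartheta+o(1)$ and $b=\pi/2-\vartheta+o(1)$. So $a>0$ where $\vartheta\ge\pi/6$, and \eqref{ab} gives $a>0$ on the rest. The same holds for $b$.

Suppose the claim holds for $U+V<S$. There $\vartheta$ increases in $V$ and decreases in $U$, so $0\le\vartheta\le\pi/2$. Integrating \eqref{ab} and using Lemma \ref{Gp},
\[
a\le\tfrac32\vartheta,\qquad b\le\tfrac32(\tfrac\pi2-\vartheta),\qquad a+b\le\tfrac{3\pi}4 .
\]
Hence $s_U+s_V=\cos a+\cos b\ge\frac14$. Integrating from the axes in the direction $(1,1)$ gives
\[
s\ge(U+V)/8 .
\]
By \eqref{ab} and the boundary values, $a$ and $b$ stay positive up to and slightly beyond $U+V=S$. The claim follows by continuity.

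Lemma \ref{two} now gives $\sigma_{UV}=O(e^{-\kappa(U+V)})$ for large $U+V$, with a smaller $\kappa$. Integrating from the axes, $\sigma_U=1+O(e^{-\kappa U})$ and $\sigma_V=e^{i\pi/4}+O(e^{-\kappa V})$. Thus $\sigma=U+e^{i\pi/4}V+O(1)$.

Finally, let $f$ be smooth, even, flat at $0$, increasing on $[0,\infty)$, and equal to $u^2$ for $|u|\ge1$. On the half-axes $+u,+v,-u,-v$ prescribe the meridians $\vartheta=0,\frac\pi2,\pi,\frac{3\pi}2$, with arclength $f$. These data are smooth. By uniqueness, the solution $q_0$ is in each quadrant an isometric copy of $q(f(u),f(v))$. This gives the estimate. The last assertion follows from the symmetry $U\leftrightarrow V$.
\end{proof}

\subsection{The expansion}

Work in core units. For small $\theta$, evaluate $q_0$ at $u=\theta(t-z)$, $v=\theta(t+z)$. Fix $M$, and let $1\le R^2\le3M\log(1/\theta)$. For $\alpha\in\{0,3\}$, write $A_\alpha=\theta a_\alpha$ and let $\pa_\alpha$ denote derivatives in the slow variables $(\theta t,\theta z)$. Put $\psi=(\Phi,A_1,A_2)$ and $\nabla_\alpha\psi=\pa_\alpha\psi-\cG_\psi a_\alpha$. On tangent vectors, $\nabla_\alpha$ acts as $\pa_\alpha-ia_\alpha$ on the Higgs component and as $\pa_\alpha$ on the other. Then \eqref{AH} reads
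\[
S:=\mathcal E(\psi)-\theta^2\nabla^\alpha\nabla_\alpha\psi=0,\qquad
S_\alpha:=\cG_\psi^*\nabla_\alpha\psi+\theta^2\pa^\beta(\pa_\beta a_\alpha-\pa_\alpha a_\beta)=0 .
\]
For arbitrary fields, gauge invariance gives
\begin{equation}\label{noether}
\cG_\psi^*S=-\theta^2\pa^\alpha S_\alpha .
\end{equation}
For a map $q$, define $a^0_\alpha[q]$ by $\nabla_\alpha\psi(q)=n(\pa_\alpha q)$.

\begin{proposition}\label{exp}
For every $N$ there is a field on $|t|,|z|\le20R/\theta$ with $S,S_\alpha=O(\theta^N)$, of the form
\[
\psi=\psi(q)+\theta^2\xi,\qquad a_\alpha=a_\alpha^0[q]+O(\theta^{2-}),\qquad q=q_0+O(\theta^{2-}),\qquad \xi=O(\theta^{0-}).
\]
These bounds hold in every $H^k(\R^2)$ and with all slow derivatives. In addition $\|\xi\|_{H^k}\le C_kR^2$ for small $\theta$, with $C_k$ independent of $N$.
\end{proposition}

We call this field the \emph{inner approximation}.

\begin{proof}
Let $\Pi^\perp$ project onto the orthogonal complement of $\ker L\oplus\operatorname{ran}\cG$ at $\psi(q)$. On this space $d\mathcal E=L$, and it is invertible. For an arbitrary smooth map $q$, seek formal series
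\[
\psi=\psi(q)+\sum_{m\ge1}\theta^{2m}\xi_m,\qquad a_\alpha=a_\alpha^0+\sum_{m\ge1}\theta^{2m}a_\alpha^m,\qquad \xi_m=\Pi^\perp\xi_m,
\]
with $\Pi^\perp S=0$ and $S_\alpha=0$. At order $\theta^{2m}$ the first equation determines $L\xi_m$ from earlier terms. The second then determines $(-\Delta+\rho)a^m_\alpha$.

So $\xi_m$ and $a^m_\alpha$ are polynomials in the derivatives of $q$. By Lemma \ref{two}, their coefficients are smooth functions of $c$ with values in every $H^k$, and all derivatives of these grow at most polynomially. Moreover $\|\xi_1\|_{H^k}\le C_k(|\pa q|^2+|\nabla\pa q|)$, with norms taken in the metric.

Everything is invariant under $y\mapsto-y$, so $\Pi S$ is a tangent vector to $M_2^0$. Its leading term is $\theta^2$ times the wave map operator of $q$. Indeed, projecting $\nabla_\alpha n$ onto the zero modes gives the Levi-Civita connection \cite[Section 2.4]{Ge}. Now put $q=q_0+\sum\theta^{2m}q_m$ in the coordinate $c$. The equation $\Pi S=0$ becomes a sequence of linear Jacobi equations
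\begin{equation}\label{jac}
\nabla_u\nabla_vq_m+\mathrm{Rm}(q_m,\pa_uq_0)\pa_vq_0=f_m ,
\end{equation}
where $f_m$ depends on $q_0,\dots,q_{m-1}$. We solve them with zero data on the axes.

Call a function \emph{tame} if each of its derivatives is $O(e^{C(|u|+|v|)})$ for some $C$. Differentiating $\nabla_v\pa_uq_0=0$ in $u$ and integrating in $v$, and conversely, shows by induction that $q_0$ is tame. By Lemma \ref{two} and Proposition \ref{wm}, the curvature at $q_0(u,v)$ is $O(e^{-\kappa(u^2+v^2)})$. Hence $\nabla\pa q_0$ is bounded, and so are the zeroth order coefficient of \eqref{jac} and the commutator $[\nabla_u,\nabla_v]$.

Suppose $f_m$ is tame. Integration along characteristics and Gronwall's inequality in $|u|+|v|$ bound $q_m$ and $\nabla q_m$ exponentially. Higher derivatives follow by induction: after differentiating \eqref{jac}, each is an integral of lower ones or is given by the equation. So every $q_m$ is tame. On our domain tame functions are $O(e^{CR})=O(\theta^{0-})$, and $|\pa q_0|\le CR$.

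Truncate the series at a high order. Then $S_\alpha=O(\theta^N)$ and $S=\cG\chi+O(\theta^N)$ for some $\chi$. We have $\cG_\psi^*\cG=-\Delta+\rho+O(\theta^{2-})$, so \eqref{noether} gives $\chi=O(\theta^N)$.
\end{proof}

\section{Perturbation of the approximate solution}

\subsection{Gauge choice and the inner estimate}

We remain in core units.

\begin{proposition}\label{inner}
Let $N$ be large, depending on $M$. Suppose the Cauchy data of a smooth solution differ from those of the inner approximation by $O(\theta^{N-1})$ in $H^2(|x|\le3R/\theta)$. Then, after a gauge transformation, the two fields $\bF$ differ by $O(\theta^{10})$ in $L^2$ on each time slice of $\{|t|+|x|\le3R/\theta-1\}$.
\end{proposition}

\begin{proof}
Let $(\Phi,A)$ be the inner approximation and $U=(\tilde\phi,\tilde a)$ a perturbation. We use the gauge of \cite{Ge}. Put $\mathfrak g=\pa^\mu\tilde a_\mu-(i\Phi,\tilde\phi)$, and add $i\mathfrak g(\Phi+\tilde\phi)$ and $\pa_\nu\mathfrak g$ to the left sides of \eqref{AH}. We get a semilinear wave system for $U$, with linear part
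\[
\mathcal PU=\begin{pmatrix}
-D^\mu D_\mu\tilde\phi+2i\tilde a^\mu D_\mu\Phi+\frac12(3|\Phi|^2-1)\tilde\phi\\[2pt]
-\pa^\mu\pa_\mu\tilde a_\nu+|\Phi|^2\tilde a_\nu-2(i\tilde\phi,D_\nu\Phi)
\end{pmatrix}.
\]
Set $\delta=\theta R$. By Proposition \ref{exp},
\[
\mathcal P=\pa_t^2-\pa_z^2+\cM+\mathcal C+\mathcal B,\qquad \cM=L\oplus(-\Delta_y+\rho)\oplus(-\Delta_y+\rho).
\]
Here $\cM$ is evaluated at $q$, and its last two blocks act on $\tilde a_0,\tilde a_3$. The multiplication operator $\mathcal C$ only couples $\tilde\phi$ with $\tilde a_0,\tilde a_3$, and $\mathcal C=O(\delta)$, $\pa_t\mathcal C=O(\delta^2)$. In $L^2(\R^3)$,
\[
\|\mathcal BU\|\le C\delta\|\pa_{t,z}U\|+C\delta^2(\|U\|+\|\nabla_yU\|).
\]
Extend $\Pi$ by zero on $\tilde a_0,\tilde a_3$. Its first and second derivatives in $t,z$ are $O(\delta)$ and $O(\delta^2)$.

For a large constant $\Lambda$ put
\[
E=\|U_t\|^2+\|U_z\|^2+\langle\cM U,U\rangle+\Lambda\delta^2\|U\|^2 .
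\]
By Lemma \ref{two}, $E$ controls $\|U^\perp\|^2+\|\nabla_yU^\perp\|^2$, where $U^\perp=(1-\Pi)U$. We pair $\mathcal PU$ with $Z=U_t-\Pi_t\Pi U$, which satisfies $\|Z\|^2\le CE$. Since $\cM_t\Pi=-\cM\Pi_t$,
\[
\langle\cM_tU,U\rangle=\langle\cM_tU^\perp,U^\perp\rangle-2\langle\cM U,\Pi_t\Pi U\rangle .
\]
Therefore
\begin{align*}
\langle\cM U,Z\rangle&=\tfrac12\pa_t\langle\cM U,U\rangle+O(\delta E),\\
\langle U_{tt}-U_{zz},Z\rangle&=\tfrac12\pa_t\big(\|U_t\|^2+\|U_z\|^2\big)-\pa_t\langle U_t,\Pi_t\Pi U\rangle+O(\delta E),\\
\langle\mathcal CU,Z\rangle&=\pa_t\langle\mathcal C\tilde\phi,(\tilde a_0,\tilde a_3)\rangle+O(\delta E).
\end{align*}
Also $\langle\mathcal BU,Z\rangle$ and $\pa_t(\Lambda\delta^2\|U\|^2)$ are $O(\delta E)$. The two extra terms under $\pa_t$ are $O(\Lambda^{-1/2}E)$, so they can be absorbed. Gronwall's inequality over $|t|\le3R/\theta$ loses a factor $e^{CR^2}\le\theta^{-3CM}$.

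Next apply $D_j$ and $\pa_j$ to the two rows of $\mathcal P$. The commutators have bounded coefficients and contain at most one derivative of $U$, so they are already controlled. The energy identities for $D^\mu D_\mu$ and $\pa^\mu\pa_\mu$ then give
\[
\sup_t\|(U,U_t)\|_{H^2\times H^1}\le\theta^{-C_0}\Big(\|(U,U_t)(0)\|_{H^2\times H^1}+\sup_t\|\mathcal PU\|_{H^1}\Big),
\]
with $C_0$ independent of $N$.

At $t=0$ take $\tilde a_0=0$, choose $\pa_t\tilde a_0$ so that $\mathfrak g=0$, and take the remaining data from the given solution. Cut these data off in the outer unit shell of the ball. Cut the residual off in $|z|\ge4R/\theta$. Then $U$ stays supported where the approximation is defined. The nonlinear terms are bounded in $H^1$ by $C\|(U,U_t)\|^2_{H^2\times H^1}$ while this norm is at most $1$. For large $N$, a continuity argument gives a solution of norm $O(\theta^{N-1-C_0})$.

By \eqref{noether}, $\mathfrak g$ solves a homogeneous linear wave equation in the cone. It vanishes initially, and so does $\pa_t\mathfrak g$, by Gauss's law. So $\mathfrak g=0$ and we have a solution of \eqref{AH} in the cone. By uniqueness it is gauge equivalent to the given one.
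\end{proof}

\subsection{Some quantities and estimates}

We return to the original units. The next lemma is a covariant form of Bogomolny's identity \cite{Bo}. It is the classical counterpart of the bound given by the supersymmetry algebra with a string charge \cite{GS}.

\begin{lemma}\label{pos}
At each point, for any fields, the following hold.
\begin{enumerate}
\item[\textup{(a)}] $\Theta(k,n)\ge0$ for all future causal $k,n$.
\item[\textup{(b)}] $|\Theta(m,n)|\le|m||n|\,e$ for spatial $m,n$.
\item[\textup{(c)}] If $k$ is future null with $|k|\simeq1$ and $m\cdot k=0$, then $|\Theta(m,n)|\le C|m||n|\sqrt{\Theta(k,\pa_t)\,e}$. The same holds with the two arguments of $\Theta$ exchanged.
\end{enumerate}
For a straight vortex, $\Theta(X_v,\pa_t)=\Theta(\pa_t,X_u)=0$.
\end{lemma}

\begin{proof}
By Lorentz covariance, continuity and bilinearity, (a) reduces to
\[
\Theta(\pa_t+\pa_z,\pa_t-\pa_z)=2\big(|D_+\Phi|^2+(\ep F_{12}-w)^2+\ep^2F_{03}^2\big).
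\]
For (b), take unit vectors and add $\Theta(\pa_t+m,\pa_t\pm n)\ge0$ to $\Theta(\pa_t-m,\pa_t\mp n)\ge0$.

For (c), we may assume that $|m|=1$ and that $n$ is future causal. The vector $k+sm+Cs^2\pa_t$ is future causal for small $|s|$. Hence $|s||\Theta(m,n)|\le C|n|(\Theta(k,\pa_t)+s^2e)$, and we optimize in $s$.

For the static vortex, the last two quantities are multiples of $e-\omega_{12}=0$. By (a), $\Theta(X_v,\cdot)=\Theta(\cdot,X_u)=0$, and this statement is covariant.
\end{proof}

Fix an admissible $\Gamma$ and a solution, and consider $t\ge0$. Let $r$ be $t$ plus the distance from $x$ to the nearest branch point. Let $\eta>0$ be a small constant.

Near a piece $S$ of string, write each point as $X(u,v)+Y$ with $Y\cdot X_u=Y\cdot X_v=0$. The functions $u,v,Y$ are Lipschitz. Define the current
\[
J_S(n)=\Theta(X_v,n)+\Theta(n,X_u)+\eta^2\,\frac{Y\cdot Y}{r^2}\,T(\pa_t,n),\qquad j_S=J_S(\pa_t).
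\]
It is nonnegative on future causal vectors, so $|J_S(n)|\le C|n|j_S$. The idea of combining an energy excess with a second moment comes from \cite{Je,CJ}. Our sign convention is $-\dv J=\pa_tJ_0-\pa_kJ_k$.

\begin{lemma}\label{one}
We have $-\dv J_S\le(C\eta/r+C_\eta)\,j_S$, with $C$ independent of $\eta$.
\end{lemma}

\begin{proof}
Differentiating the orthogonality relations gives the Minkowski gradients
\[
\nabla v=\frac{X_u}{X_u\cdot X_v}+O(|Y|),\qquad \nabla u=\frac{X_v}{X_u\cdot X_v}+O(|Y|),\qquad\nabla(Y\cdot Y)=2Y .
\]
Since $X_v=b'(v)$, the first term of $J_S$ has divergence $\Theta(b'',\nabla v)$. As $b''\cdot X_v=0$, Lemma \ref{pos} bounds this by
\[
C\,\Theta(\pa_t,X_u)+C|Y|\sqrt{\Theta(X_v,\pa_t)\,e}\le C_\eta j_S .
\]
The second term is treated in the same way.

In the third term, $\nabla(r^{-2})$ is future causal, so its contribution to $-\dv J_S$ is nonpositive. What remains is $-2\eta^2r^{-2}T(\pa_t,Y)$. We have $2T(\pa_t,Y)=\Theta(Y,\pa_t)+\Theta(\pa_t,Y)$. By (c) this contribution is at most $C\eta^2r^{-2}|Y|\sqrt{j_Se}\le C\eta j_S/r$.
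\end{proof}

We now build one current $J$ on $\U\cap\{t\ge0\}$. Put a branch point at the origin and let $\tau=t+|z|$. For $r<4r_*$, where $r_*\ll\eta$, the sheets are graphs $y=\pm\sigma(t,z)$ with $|\sigma|\simeq\tau^2$ and $|\nabla\sigma|\le C\tau$. Let $J_\pm$ be their currents, in the parametrization \eqref{graph}. Let $J_\circ$ be the current of the plane $y=0$.

Choose a smooth nondecreasing $h$ with $h(s)+h(-s)=1$, $h=1$ on $[1-\eta,\infty)$ and $h'\le\frac12+\eta$. Let $\chi$ be a cutoff in $|y|/\tau$, equal to $1$ for $|y|\le\eta\tau$ and to $0$ for $|y|\ge2\eta\tau$. Set
\[
J=\chi\sum_\pm h\big(\pm\Re(y/\sigma)\big)J_\pm+(1-\chi)J_\circ .
\]
This does not depend on the sign chosen for $\sigma$.

For $r\ge3r_*$, use a fixed partition of unity to join this current to the currents $J_S$ near $\Gamma$ and to $T(\pa_t,\cdot)$ away from $\Gamma$. On overlaps the densities are comparable, so this costs $Cj$ in the divergence, where $j=J(\pa_t)$. The density $j$ is a nonnegative quadratic form in $\bF$, and $j\le Ce$.

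Let $W$ be the set where $\tau\le r_*$, $|y|\le2\eta\tau$ and $|y\pm\sigma|\ge\eta|\sigma|$ for both signs. It contains the region between the two sheets in which we interpolate.

\begin{lemma}\label{div}
If $\eta$ and then $r_*$ are small enough,
\[
-\dv J\le\Big(\frac{0.05}r+C\Big)j+\frac{2.2}{\max(t,|z|)}\,\mathbf 1_W\,e .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{one}, only the derivatives of the cutoffs remain. The foot points on the sheets lie within $O(\tau^2)$ of $(t,z)$. On the support of $\nabla\chi$ we have $J_\pm-J_\circ=O(\tau e)$, $|\nabla\chi|\le C_\eta/\tau$ and $e\le C_\eta j$. This contributes $C_\eta j$.

The gradient of $h(\Re(y/\sigma))$ is a vector in the $y$-plane of length at most $(\frac12+\eta)/|\sigma|$, plus $O(\eta/\tau^2)$. Between the two sheets, $X_v$ and $X_u$ differ by the $y$-vectors $2\sigma_v$ and $2\sigma_u$, up to $O(\tau^2)$. The values of $Y\cdot Y$ differ by $O(\eta\tau^3)$. By Lemma \ref{pos}(b) the contribution is at most
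\[
\Big((1+2\eta)\frac{|\sigma_u|+|\sigma_v|}{|\sigma|}+\frac{C\eta}\tau+C\Big)e .
\]
By \eqref{model} and \eqref{graph},
\[
\frac{|\sigma_u|+|\sigma_v|}{|\sigma|}\le\frac{2(|u|+|v|)}{\cos(\pi/8)(u^2+v^2)}\le\frac{4}{\cos(\pi/8)(|u|+|v|)}\le\frac{2.17}{\max(t,|z|)} .
\]
For $\tau\le r_*$ this term is supported in $W$. For $\tau\ge r_*$ we have $e\le Cj$ on its support.
\end{proof}

Pointwise we only know that $e\le C\tau^{-2}j$ on $W$. The next lemma improves the factor to almost $1$ after integration in $y$. Fix a large constant $M$ and put
\[
R^2=M\log(1/\ep),\qquad r_1=\sqrt\ep\,R,\qquad \zeta(t)=\int_{\{t+|x|<R_0,\ r\ge r_1/2\}}j\,dx .
\]

\begin{lemma}\label{slice}
There is $\kappa_0>0$ such that, if $M$ is large and $\zeta(t)\le\kappa_0(t+r_1)^3$, then for every $z$ with $0.9r_1\le\tau\le r_*$,
\[
\int\mathbf 1_W\,e\,dy\le1.1\int_{|y|\le4\eta\tau}j\,dy+\ep^{10}.
\]
\end{lemma}

\begin{proof}
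For each of $J_\pm,J_\circ$ we have $2X_v=\pa_t+\pa_z+O(\tau)$ and $2X_u=\pa_t-\pa_z+O(\tau)$. The components $\omega_{23},\omega_{31}$ are, up to sign, $\frac12(\Theta(\pa_t,\pa_k)-\Theta(\pa_k,\pa_t))$ for $k=1,2$. Using Lemma \ref{pos}(c) we get
\begin{equation}\label{pt}
(1-C\tau)e\le j+\omega_{12},\qquad |\omega_{23}|+|\omega_{31}|\le C\big(\sqrt{je}+\tau e\big).
\end{equation}

Take a cutoff $\Xi\in[0,1]$ that equals $1$ within distance $\eta|\sigma|/2$ of $W$, in the variable $y$. Let it be supported where $|y\pm\sigma|\ge\eta|\sigma|/4$ and $|y|\le4\eta\tau$. We can define it for $\tau\le2r_*$, with $|\nabla_y\Xi|\le C\tau^{-2}$ and $|\pa_z\Xi|\le C\tau^{-1}$. On its support $e\le C\tau^{-2}j$.

Put $m(z)=\int\Xi\,\omega_{12}\,dy$. Since $d\omega=0$,
\[
m'=\int\pa_z\Xi\,\omega_{12}+\pa_1\Xi\,\omega_{23}+\pa_2\Xi\,\omega_{31}\,dy .
\]
By \eqref{pt}, $|m|/\tau+|m'|\le C\tau^{-3}\int_{|y|\le4\eta\tau}j\,dy$. Integrate over the interval of length $\tau$ that starts at $z$ and goes outward. We obtain
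\begin{equation}\label{m}
|m(z)|\le C\tau^{-3}\zeta(t)\le C\kappa_0 .
\end{equation}

Let $c_0$ be a small constant. If $\int\Xi e\,dy\ge c_0$, the lemma follows from \eqref{pt} and \eqref{m}, provided $\kappa_0\ll c_0$.

Suppose instead that $\int\Xi e\,dy<c_0$. For a large constant $L_0$, use the weight
\[
\Xi'=\big(e^{-\operatorname{dist}(y,W)/(L_0\ep)}-\ep^{10}\big)_+ .
\]
We have $|\sigma|\ge cM\ep\log(1/\ep)$. So for large $M$, every square of side $L_0\ep$ that meets the support of $\Xi'$ lies in $\{\Xi=1\}$. On such a square $\Xi'+\ep^{10}$ varies by a bounded factor. Take a partition of unity subordinate to these squares, apply Lemma \ref{jacobian} to each piece, and sum:
\[
\Big|\int\Xi'\omega_{12}\,dy\Big|\le\Big(\frac C{L_0}+C_{L_0}\sqrt{c_0}\Big)\int_{\{\Xi=1\}}(\Xi'+\ep^{10})\,e\,dy .
\]
Choose $L_0$, and then $c_0$, so that the bracket is at most $0.01$. Since $\Xi'=1-\ep^{10}$ on $W$, \eqref{pt} gives the result.
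\end{proof}

\subsection{The initial data}

\begin{proposition}\label{data}
For large $M$ there are smooth finite energy solutions of \eqref{AH} whose energy measures at $t=0$ converge to that of $\Gamma$ near $\overline\U$, and for which
\begin{equation}\label{hyp}
\zeta(0)+\sup_{0\le t\le2r_1}\int_{r_1/2\le r\le2r_1}j\,dx=o(r_1^3).
\end{equation}
The corresponding bound holds for negative times.
\end{proposition}

\begin{proof}
\emph{Step 1: near a branch point.} For $|x|\le4r_1$ use the inner approximation, with $q_0$ rotated or reflected to fit $\Gamma$. By Proposition \ref{wm} and the intermediate value theorem, we can choose $\theta=\sqrt\ep(1+O(R^{-2}))$ so that the vortex centers of $q_0$ lie exactly on $\Gamma$ at $t=0$, $z=\pm4r_1$. The arguments agree by symmetry, so only the modulus has to be matched. We claim that, for each $t\ge0$, the inner approximation satisfies
\begin{equation}\label{annulus}
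\int_{r_1/2\le r\le4r_1}j\,dx\le C\theta^2r_1\le Cr_1^3/R^2 .
\end{equation}

It suffices to bound the integral in $y$ by $C\theta^2$, and we do so in core units. Suppose first that $\tau\ge r_1/4$. Then the centers are at distance $\simeq R^2$ from each other. They differ by $O(1)$ from $\Gamma$, and their slopes differ by $O(\theta)$ from those of $\Gamma$. Consider the discs of radius $\eta|\sigma|/2$ about them. By Lemma \ref{two} and Proposition \ref{exp}, for large $M$ the energy outside the discs is $O(\theta^3)$. Inside a disc $J=J_\pm$, and $\bF$ is within $O(\theta^{2-})$ in $L^2(dy)$ of the straight vortex with the same center and slopes. By the last assertion of Lemma \ref{pos}, the first two terms of $j$ contribute $O(\theta^2)$. The third contributes $O(\ep^2/r_1^2)=O(\theta^2)$. If $\tau\le r_1/4$, then $|y|\ge r_1/4$, and the energy there is $O(\theta^3)$. This proves \eqref{annulus}.

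\emph{Step 2: away from the branch points.} Near $t=0$ the sheets are smooth. The bounds are uniform up to the branch points, because $\sigma_*$ is polynomial in each quadrant. Choose a smooth orthonormal normal frame, oriented as for a straight vortex, and regard $Y$ as a complex number.

Modify the unit vortex by $O(\ep^{10})$ so that it is pure gauge outside the radius $K\log(1/\ep)$, for a fixed $K$. Pull it back by $Y/\ep$, and continue it by the vacuum. For large $M$ the tubes are disjoint where $r\ge3r_1$.

The differential of $Y$ is within $O(|Y|)$ of the normal projection of the tangent plane. So $\bF$ differs from that of a straight vortex by $O(|Y||\bF|)$, up to the truncation error. Hence the energy measure converges to that of $\Gamma$, and
\[
\int_{r\ge3r_1}j\,dx\le C\ep^2+C\ep^2/r_1\le Cr_1^3/R^4 .
\]
In core units, the error in Gauss's law is $O(\ep)$ with exponential decay, along a length $O(1/\ep)$. Its squared $L^2$ norm is $O(\ep)$.

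\emph{Step 3: gluing.} Work in core units on the shell $4r_1-\ep\le|x|\le4r_1$, which has thickness one. Near each of the four points where $\Gamma$ crosses it, both sets of data are within $O(\theta^{1-})$ of the same static unit vortex. This identifies the two line bundles there. On the rest of the shell identify them by matching the phases of $\Phi$. Where both identifications are defined they differ by $O(\theta^{1-})$, so we can interpolate them.

The two sets of data now differ by $O(\theta^{1-})$ in $H^k$ of the shell, and we join them with a cutoff. The result is a section of a line bundle over a ball $B$ slightly larger than $\{|x|\le R_0\}$, and we trivialize the bundle.

\emph{Step 4: Gauss's law.} The error $f=(i\Phi,D_t\Phi)-\pa_jF_{0j}$ has $\|f\|_{L^2}=O(\theta^{1-})$ in core units. Solve $(-\Delta+|\Phi|^2)\chi=f$ in $B$ with $\chi=0$ on $\pa B$. The operator is uniformly coercive, so $\|\chi\|_{H^1}=O(\theta^{1-})$. Subtract $(i\Phi\chi,\nabla\chi)$ from $(D_t\Phi,F_{0j})$. Gauss's law now holds.

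In the original units, Steps 3 and 4 change $\bF$ by $O(\ep\theta^{2-})=o(r_1^3)$ in squared $L^2$ norm. Thus $\zeta(0)=o(r_1^3)$. Extend the data to $\R^3$ by Lemma \ref{ext}, and solve.

Inside the shell $f=O(\theta^N)$. Conjugating the coercive operator by an exponential weight, and using interior estimates, gives $\chi=O(\theta^{N-1})$ in $H^3(|x|\le3R/\theta)$, in core units. So Proposition \ref{inner} applies. With \eqref{annulus} it gives the rest of \eqref{hyp}. Nothing used the direction of time.
\end{proof}

\subsection{Bootstrap}

\begin{proposition}\label{boot}
For the solutions of Proposition \ref{data}, $\zeta(t)\le o(r_1^3)\,(1+t/r_1)^{5/2}$, uniformly for $0\le t<R_0$. In particular $\zeta\to0$ uniformly.
\end{proposition}

\begin{proof}
Let $\chi_1$ be a cutoff in $r/r_1$, equal to $0$ for $r\le r_1$ and to $1$ for $r\ge2r_1$. Put $\tilde\zeta=\int_{t+|x|<R_0}\chi_1j\,dx$. By \eqref{hyp}, $\zeta=\tilde\zeta+o(r_1^3)$, and $\zeta=\tilde\zeta$ for $t\ge2r_1$. The flux of $J$ through the lateral boundary of $\U$ has the favorable sign.

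As long as $\zeta(t)\le\kappa_0(t+r_1)^3$, Lemmas \ref{div} and \ref{slice} give
\[
\tilde\zeta'\le\frac C{r_1}\zeta+C\ep^{10}\quad(t\le2r_1),\qquad
\zeta'\le\Big(\frac5{2t}+C\Big)\zeta+C\ep^{10}\quad(t\ge2r_1),
\]
because $2.2\cdot1.1+0.05<\frac52$. Gronwall's inequality gives the stated bound on this time interval. The bound is $o(1)(t+r_1)^3$. So by continuity the interval is all of $[0,R_0)$ when $\ep$ is small.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{branched}]
Take the solutions of Proposition \ref{data}. The local energy inequality gives the asserted bound on all slices. The reflection $(t,y,z)\mapsto(-t,y,-z)$ preserves admissibility, so it suffices to treat $t>0$.

Let $\Theta$ be a weak limit along a subsequence. It is divergence free in both indices. Its density with respect to $\Theta^{00}$ satisfies the inequalities of Lemma \ref{pos}. By Proposition \ref{boot} it is supported on $\Gamma$, and $\Theta(X_v,\pa_t)=\Theta(\pa_t,X_u)=0$. By Lemma \ref{pos}(c) it vanishes when the first argument is orthogonal to $X_v$ or the second is orthogonal to $X_u$. So locally $\Theta^{\mu\nu}$ is the image under $X$ of $X_v^\mu X_u^\nu\,m$, for a measure $m$ in $(u,v)$.

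The two conservation laws give $\pa_u(X_v^0m)=0$ and $\pa_v(X_u^0m)=0$. Since $X_v$ depends only on $v$ and $X_u$ only on $u$, the measure $m$ is a locally constant multiple of $du\,dv$.

Every component of $\Gamma\cap\U\cap\{t>0\}$ reaches $t=0$ along a null curve that avoids the branch points. For each test function $f$, the integral $\int fe\,dx$ is Lipschitz in $t$, uniformly in $\ep$. So the initial energy determines the constant, which is $4\pi$. Thus $\Theta=\Theta[\Gamma]$, and the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Apply Theorem \ref{branched} to the surfaces $\Gamma_\ell$ of Proposition \ref{approx}, and let $\ell=\ell(\ep)\to0$ slowly enough. For straight strings also let $R_0\to\infty$ slowly. The energies on slices stay locally bounded, and $\Theta(\Phi_\ep,A_\ep)\rightharpoonup\Theta[\Gamma]$.

By the conservation laws, $\Theta^{0\nu}$ and $\Theta^{\mu0}$ are weakly equicontinuous in $t$. They therefore converge on each slice. This gives the corollary.
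\end{proof}

\chapter{Appendix}

The first lemma is a small energy Jacobian estimate, in the spirit of \cite{JS}.

\begin{lemma}\label{jacobian}
Let $\ep=1$, let $Q\subset\R^2$ be a square of side $L_0$, and suppose that
\[
E=\int_Q|D_1\Phi|^2+|D_2\Phi|^2+F_{12}^2+w^2\le1 .
\]
For every Lipschitz function $f$ that vanishes on $\pa Q$,
\[
\Big|\int_Qf\,\omega_{12}\Big|\le\|\nabla f\|_{L^\infty}E+C_{L_0}\|f\|_{W^{1,\infty}}E^{3/2}.
\]
\end{lemma}

\begin{proof}
In the Coulomb gauge on $Q$ we have $\|A\|_{H^1}\le C\sqrt E$. Also $\|1-|\Phi|\|_{H^1}\le C\sqrt E$. So $\nabla\Phi=D\Phi+iA\Phi$ is $O(\sqrt E)$ in $L^2$. By Poincar\'e's inequality, after a constant change of phase, $\Phi=1+p_1+ip_2$ with $\|p_k\|_{H^1}\le C\sqrt E$.

Put $V=\nabla p_2-A$. Since $H^1\subset L^4$, we have $D\Phi=\nabla p_1+iV$ and $w=-p_1$, up to errors $O(E)$ in $L^2$. Moreover $\operatorname{curl}V=-F_{12}$. Hence $\omega_{12}=2\operatorname{curl}(p_1V)+O(E^{3/2})$ in $L^1$. Integrate by parts and use $\int2|p_1||V|\le E+CE^{3/2}$.
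\end{proof}

\begin{lemma}\label{ext}
Let smooth Cauchy data satisfy Gauss's law on a closed ball. Their restriction to any smaller concentric ball extends to smooth data on $\R^3$ that satisfy Gauss's law and equal $(1,0,0,0)$ outside a compact set.
\end{lemma}

\begin{proof}
Extend the data smoothly so that they equal $(1,0,0,0)$ far away. The error $f$ in Gauss's law has compact support in the exterior of the smaller ball. Add to $D_t\Phi$ an imaginary bump function, supported where $\Phi=1$, to arrange $\int f=0$. The exterior is connected, so $f$ is the divergence of a smooth vector field with compact support there. Add this field to $F_{0j}$.
\end{proof}

\end{document}
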